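\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\D}{\nabla}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\capa}{\operatorname{cap}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[A Sard theorem for the fractional obstacle problem]{A Sard theorem for the frequencies of the fractional obstacle problem}
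\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for $0<s<1/2$, and in every dimension, the set of
homogeneities of blow-ups in the obstacle problem for $(-\Delta)^s$
has Hausdorff dimension zero. We also show that the Almgren rescalings
of a solution travel a distance at most $|\log r|^{o(1)}$ before they
reach the scale $r$. Both facts follow from an approximation theorem:
up to an error $\e$, the solutions of bounded frequency belong to a
semialgebraic family of complexity $\e^{-o(1)}$.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

\subsection{The fractional obstacle problem}
Let $0<s<1$ and $a=1-2s$. The extension of Caffarelli and Silvestre
\cite{CS} turns the obstacle problem for $(-\Delta_x)^s$ in $\R^n$ into
a local problem in $\R^{n+1}$. Write $L_a=\div(|y|^a\D\,\cdot\,)$ and
$\pa_y^au(x)=\lim_{y\to0+}y^au_y(x,y)$. For the zero obstacle the
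problem reads
\begin{equation}\label{eq:problem}
L_au=0\quad\text{in }B_R\setminus B_R',\qquad
\min\{u,-\pa_y^au\}=0\quad\text{on }B_R',
\end{equation}
where $B_R'=B_R\cap\{y=0\}$. By a \emph{solution} we mean a weak
solution of \eqref{eq:problem} in $W^{1,2}_{\rm loc}(B_R,|y|^a)$ that is
even in $y$.

The study of the free boundary rests on Almgren's frequency
\[
N(u,r)=\frac{r\int_{B_r}|\D u|^2|y|^a}{\int_{\pa B_r}u^2|y|^a},
\]
which is nondecreasing in $r$, see \cite{CSS}. As a consequence,
blow-ups are homogeneous solutions of \eqref{eq:problem}. The same
functions arise as blow-ups for smooth obstacles, at points of finite
order \cite{GRO}.

\subsection{Admissible frequencies}

\begin{definition}
We denote by $\cF_{n,s}$ the set of $\lambda\ge0$ for which there is a
nonzero $\lambda$-homogeneous solution in $\R^{n+1}$.
\end{definition}

Describing $\cF_{n,s}$ is a basic open problem of the theory. For $n=1$
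it consists of the numbers $2j$, $2j+2s$ and $2j+1+s$, $j=0,1,\dots$.
Focardi and Spadaro \cite{FS} proved that in any dimension these are the
only frequencies on the free boundary outside a set of dimension $n-2$.
The known restrictions on $\cF_{n,s}$ itself take the form of gaps.
Those next to $1+s$ go back to \cite{CSS}, and gaps around even integers
were derived from epiperimetric inequalities in \cite{CSV,Car}.
Carducci and Colombo \cite{CC} found explicit gaps by comparing Neumann
and Dirichlet eigenvalues on the sphere. For $s=1/2$, Franceschini and
Savin \cite{FrS} excluded the intervals $(2j,2j+1)$, and announced
homogeneous solutions whose frequencies are not in the planar list. For
$n\ge2$ these results leave open whether $\cF_{n,s}$ can contain an
interval.

Frequencies are critical values of an energy on the sphere. For a smooth
energy one could appeal to Sard's theorem, and for an analytic one to the
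\L ojasiewicz--Simon inequality \cite{Sim}. Here, however, the
Lyapunov--Schmidt reduction only gives a $C^{1,1}$ function of a large
number of variables, and the critical values of such a function may fill
an interval.

Our starting point is the paper of Jeon and Petrosyan \cite{JP}, where
growth estimates for $L_a$ lead to the regularity of almost minimizers.
Their treatment of the obstacle problem covers $s\ge1/2$. We work in the
complementary range, in which a strong growth estimate turns out to hold
for the difference of any two solutions.

\subsection{Main results and structure of the paper}
From now on $0<s<1/2$ and $n\geq1$.

\begin{maintheorem}\label{mthm:I}
For every $\Lambda>0$ there are $C$ and $\beta\in(0,1)$, depending on
$n,s,\Lambda$, such that for $0<\e<1/2$ the set
$\cF_{n,s}\cap[0,\Lambda]$ can be covered by $\exp(C|\log\e|^\beta)$
intervals of length $\e$. In particular, $\cF_{n,s}$ is nowhere dense
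and has Hausdorff dimension zero.
\end{maintheorem}

The second result is a \L ojasiewicz estimate with a subpolynomial loss.
Put
\[
\varphi_t=u(e^t\,\cdot\,)/\|u(e^t\,\cdot\,)\|_{L^2(\pa B_1,|y|^a)}.
\]

\begin{maintheorem}\label{mthm:II}
Let $u\not\equiv0$ be a solution in $B_2$ with $N(u,1)\le\Lambda$. There
are $C$ and $\beta\in(0,1)$, depending on $n,s,\Lambda$, such that
\[
\int_{-T}^0\|\pa_t\varphi_t\|_{L^2(\pa B_1,|y|^a)}\,dt\le
\exp\bigl(C(\log T)^\beta\bigr)\qquad\text{for }T\ge2.
\]
\end{maintheorem}

Almgren's formula alone gives the bound $CT^{1/2}$. A bound independent
of $T$ would imply the uniqueness of blow-ups.

Both theorems are deduced from the next one. For an integer $k\ge1$, let
$\cS(T)$ be the set of solutions in $B_{e^T}$ with
\begin{equation}\label{eq:class}
\|u\|_1=1,\qquad \|u\|_{x,2r}\le2^k\|u\|_{x,r}\quad\text{whenever }
x\in\R^n,\ B_{2r}(x)\subset B_{e^T}.
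\end{equation}
Here $\|u\|_{x,r}^2$ is the $|y|^a$-weighted mean of $u^2$ over
$B_r(x)$, and $\|u\|_r=\|u\|_{0,r}$. A semialgebraic set has
\emph{complexity} at most $K$ if it is described by sign conditions on
polynomials whose degrees add up to at most $K$. The complexity of a
function is that of its graph.

\begin{maintheorem}\label{mthm:III}
There are $d$, $C$ and $\beta\in(0,1)$, depending on $n,s,k$, with the
following property. For every $L\ge1$ there is a semialgebraic function
$F\colon[0,1]^d\times B_1\to\R$ of complexity at most $\exp(CL^\beta)$
such that each $u\in\cS(CL)$ satisfies
$\sup_{B_1}|u-F(p,\cdot)|\le e^{-L}$ for some $p$.
\end{maintheorem}

We do not prove that $\cF_{n,s}$ is discrete or that blow-ups are
unique, and the method does not cover $s\ge1/2$. The assumption $s<1/2$
is used in two essential ways. It makes the intervals $(j+2s,j+1)$,
familiar from \cite{CC}, nonempty. It also gives small neighborhoods of
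the free boundary a polynomially small capacity.

The idea of replacing smoothness by semialgebraic approximation in
Sard's theorem is due to Yomdin, see \cite{YC}. We prove
Theorem~\ref{mthm:III} by induction on $n$ and on an integer rank.
Section~\ref{sec:growth} contains a three-ball inequality for
differences of solutions. In Section~\ref{sec:rank} we use it to show
that, away from a single point, either the rank drops or the solution is
polynomially close to a cylinder. In Section~\ref{sec:newton} we improve
approximations by a version of the active set Newton method \cite{HIK}.
The remaining point is treated in Section~\ref{sec:axis} by counting
orbits of the rescaling flow, in the spirit of \cite{Yom}. The main
results are proved in Section~\ref{sec:proofs}.
Appendix~\ref{sec:semi} lists the quoted facts on semialgebraic sets and
Lipschitz selections. Appendix~\ref{sec:green} proves the approximation
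theorem for Green functions that the Newton method needs.

\subsection{Notation}
Points of $\R^{n+1}$ are written $X=(x,y)$, and $x\in\R^n$ is identified
with $(x,0)$. Unless stated otherwise, balls are centered on $\R^n$. We
put $B_r^+=B_r\cap\{y>0\}$. All functions on $\R^{n+1}$ are even in $y$.
We set
\[
u_{x,r}=u(x+r\,\cdot\,)/\|u\|_{x,r},\qquad u_t=u_{0,e^t}.
\]
We call $(x,r)$ a \emph{$T$-pair}, and $u_{x,r}$ a
\emph{$T$-rescaling}, if $|x|\le e^T$ and $e^{-T}\le r\le e^T$.

The letters $C$ and $c$ denote large and small positive constants. They
may depend on $n,s,k$ and on the number of variables of the
semialgebraic sets involved, which always stays bounded. They never
depend on $u$, on complexities or on accuracies. The parameters $L,S,T$
are assumed large, and $\e,\eta,\theta,\zeta$ small. We write
$A\approx B$ if $cB\le A\le CB$.

\section{Growth estimates for differences of solutions}\label{sec:growth}

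\subsection{Known facts}
We use the following results from \cite{CSS}, see also \cite{FS}. If $u$
is a solution in $B_1$, then $u\in C^{0,2s}(\overline{B_{1/2}^+})$, and
$\D_xu$ and $y^au_y$ are H\"older continuous there, with norms at most
$C\|u\|_1$. Hence $X\cdot\D u$ is H\"older continuous too. With
$H(t)=\|u(e^t\,\cdot\,)\|^2_{L^2(\pa B_1,|y|^a)}$ and $N=N(u,e^t)$, we
have
\begin{equation}\label{eq:almgren}
H'=2NH,\qquad N'=2\|\pa_t\varphi_t\|^2_{L^2(\pa B_1,|y|^a)}.
\end{equation}
It follows that a bound $\|u\|_1\le A\|u\|_{1/2}$ implies the doubling
inequality in \eqref{eq:class} for all balls in $B_{1/8}$, with
$k=k(n,s,A)$. Normalized homogeneous solutions of degree at most $k$
belong to every $\cS(T)$.

Let $\cW(B_R)$ be the class of $w\in W^{1,2}_{\rm loc}(B_R,|y|^a)$ such
that $L_aw=0$ off $\R^n$ and
\begin{equation}\label{eq:W}
\int\D w\cdot\D(\phi w)|y|^a\le0\qquad\text{for all }
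0\le\phi\in C_0^\infty(B_R).
\end{equation}
Such functions satisfy Caccioppoli's inequality, and $w^2$ is
$L_a$-subharmonic. Thus the solid and spherical means of $w^2$ are
nondecreasing, and $\sup_{B_{r/2}}|w|\le C\|w\|_r$, see \cite{CSS,FKS}.
The class is closed under scalar multiples and local $L^2$ limits. It
contains all differences of solutions. Therefore it contains, for every
solution $u$, the functions $u$, $X\cdot\D u-\lambda u$ and
$\pa_zu=z\cdot\D_xu$, where $\lambda\in\R$ and $z\in\R^n$.

\subsection{A three-ball inequality}
Put $\gamma_j=j+s+1/2$. Step 1 below is a weighted positivity property
of $(-\Delta)^s$, of the kind studied by Eilertsen \cite{Eil}.

\begin{lemma}\label{lem:three}
For every integer $j\ge0$ there are $C$ and $\kappa\in(0,1/2-s)$ such
that for $w\in\cW(B_R)$ and $0<r\le\rho\le R$,
\[
\|w\|_\rho\le C(\rho/r)^{\gamma_j-\kappa}\|w\|_r
+C(\rho/R)^{\gamma_j+\kappa}\|w\|_R.
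\]
\end{lemma}

\begin{proof}
Write $X=e^t\omega$, $\gamma=\gamma_j$, $\nu=n-2s$ and
$z=\gamma+i\tau$. In this proof $(\cdot,\cdot)$ and $\|\cdot\|$ refer to
$L^2(\pa B_1,|y|^a)$, and
\[
\mathfrak a_z(\phi,\psi)=(\D_\omega\phi,\D_\omega\psi)-z(z+\nu)(\phi,\psi).
\]
The eigenvalues with a Dirichlet condition on the equator $\{y=0\}$
correspond to the homogeneities $l+2s$, $l=0,1,\dots$. Hence $z(z+\nu)$
stays at a positive distance from them. For a trace $g$ on the equator,
let $h$ be the function with this trace for which $|X|^zh(\omega)$ is
$L_a$-harmonic off $\R^n$.

\medskip\noindent\emph{Step 1.} We claim that
$\Re\mathfrak a_z(h,h)\ge c\|h\|^2$. By orthogonality we may assume that
$g$ is a normalized spherical harmonic of degree $l$. Then
$\mathfrak a_z(h,h)$ is a positive multiple, depending on $s$ only, of
\[
\frac{\Gamma(\xi+s)}{\Gamma(\xi)}\cdot\frac{\Gamma(\xi'+s)}{\Gamma(\xi')},
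\qquad \xi=\frac{l-z}2,\quad\xi'=\frac{l+z+\nu}2.
\]
Indeed, this is the classical formula for $(-\Delta)^s(|x|^zg)$, see
e.g.\ \cite{DKK}, continued analytically in $z$.

By Euler's product formula, the argument of $\Gamma(\xi+s)/\Gamma(\xi)$
has the sign of $\Im\xi$. Its absolute value is the total angle under
which the intervals $[-q-s,-q]$, $q=0,1,\dots$, are seen from $\xi$.
Modulo $1$, the number $\Re\xi$ is at distance $1/4$ from their
midpoints. If we enlarge the intervals to length $1/2$ and let $q$ run
over $\mathbb Z$, the angle becomes exactly $\pi/2$, by reflection in
the vertical line through $\xi$. Since $s<1/2$, the original angle is at
most $\min\{C|\tau|,\pi/2-c\}$.

For $\xi'$ we have $\Re\xi'\ge1/2$. Comparing each interval with its
translate by $1/2$, we bound the angle by $\min\{C|\tau|,\pi/4\}$. The
two arguments have opposite signs, so
\[
|\arg\mathfrak a_z(h,h)|\le\min\{C|\tau|,\pi/2-c\}.
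\]
Since $|\Im\mathfrak a_z(h,h)|=(2\gamma+\nu)|\tau|\,\|h\|^2$, the claim
follows for $\tau\neq0$, and by continuity for $\tau=0$.

\medskip\noindent\emph{Step 2.} Let $\chi$ be a radial cutoff supported
in $B_R\setminus\{0\}$, and let $f=|X|^2|y|^{-a}L_a(\chi w)$ off $\R^n$.
Put $U=\int e^{-zt}\chi w\,dt$ and $\hat f=\int e^{-zt}f\,dt$. Then
$\mathfrak a_z(U,\psi)+(\hat f,\psi)=0$ for all $\psi$ vanishing on the
equator. Inequality \eqref{eq:W} with
$\phi=\chi^2|X|^{-2\gamma-\nu}$ and Plancherel's theorem give
\[
\Re\int\bigl[\mathfrak a_z(U,U)+(\hat f,U)\bigr]d\tau\le0.
\]
Let $h$ and $h^*$ be the extensions of the trace of $U$ corresponding to
$z$ and $\bar z$. Then $\|h^*\|=\|h\|$ and $\|U-h\|\le C\|\hat f\|$, and
the bracket equals $\mathfrak a_z(h,h)+(\hat f,h^*)$. By Step 1,
$\int\|U\|^2d\tau\le C\int\|\hat f\|^2d\tau$.

Let $b_l=e^{-2\gamma l}\|w\|_{e^l}^2$. The last estimate, Caccioppoli's
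inequality and the monotonicity of means give
$\sum_{p<l<q}b_l\le C(b_p+b_q)$ for all $p<q\le\log R$. By hole filling,
$b_l\le\frac14(b_{l-l_0}+b_{l+l_0})$ for some fixed $l_0$. We may assume
$r=1$. The discrete maximum principle along the multiples of $l_0$,
together with the monotonicity of means, completes the proof.
\end{proof}

As a first consequence, a function in $\cW$ is almost determined by
finitely many of its values. The iteration in part (ii) is the one used
in \cite{BH}.

\begin{lemma}\label{lem:sample}
\begin{enumerate}
\item[(i)] For every $j\geq0$ there is a finite set
$\{X_l\}\subset B_{1/2}^+$ such that, with $\Pi w=(w(X_l))_l$,
\[
\sup_{B_2}|w|\le C|\Pi w|+CR^{-j-1/2}\|w\|_R
\qquad\text{for }w\in\cW(B_R),\ R\ge4.
\]
\item[(ii)] There is a set of at most $L^C$ points of $B_{1/2}^+$ such
that every $w\in\cW(B_{1/2})$ vanishing at these points satisfies
$\sup_{B_{1/8}}|w|\le e^{-L}\|w\|_{1/2}$.
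\end{enumerate}
\end{lemma}

\begin{proof}
Take an $h^2$-net of $B_{1/2}\cap\{y\ge h\}$. We use gradient estimates
in $\{y\ge h\}$ and the small measure of the remaining strip. For
$1/4\le\rho\le1/2$ and $\ell\ge4h$ this gives
\[
\|w\|_\rho\le\max_{\rm net}|w|+Ch^{1/2}\sup_{B_{\rho+2h}}|w|
\le\max_{\rm net}|w|+Ch^{1/2}\ell^{-C}\|w\|_{\rho+\ell}.
\]
For (i), take $\rho=1/2$, $\ell=1$ and $h$ small, and apply
Lemma~\ref{lem:three} with the radii $1/2$, $4$, $R$. For (ii), take
$\ell=1/(8L)$ and $h=L^{-C}$, and iterate.
\end{proof}

From now on $\Pi$ is the map from (i) with $j=k$, and $d_0$ is the
number of its components. For $u,v\in\cS(T)$ we then have
\begin{equation}\label{eq:embed}
|\Pi u|\approx1,\qquad\sup_{B_2}|u-v|\le C|\Pi u-\Pi v|+Ce^{-T/2}.
\end{equation}

\subsection{A capacity estimate}
Let $\capa$ be the capacity for $L_a$ in $\R^{n+1}$, so that
$\capa B_r'=cr^{n-2s}$. The capacitary potential $\psi_Z$ of a compact
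set $Z\subset\R^n$ satisfies
\begin{equation}\label{eq:psi}
\psi_Z(X)\le C\operatorname{dist}(X,Z)^{2s-n}\capa Z,\qquad
\|\psi_Z\|_1^2\le C\capa Z.
\end{equation}

\begin{lemma}\label{lem:cap}
Let $Z_\theta(u)=\{x\in\overline{B_1'}:u(x)+|\pa_y^au(x)|\le\theta\}$.
There is $\alpha\in(0,1)$ such that
$\capa Z_\theta(u)\le C\theta^\alpha$ for all $u\in\cS(2)$ and
$\theta>0$.
\end{lemma}

\begin{proof}
For a nonzero solution $u$, the set $Z_0(u)$ has Hausdorff dimension at
most $n-1$. For the part on the free boundary this is
\cite[Theorem~1.1]{FS}. Near an interior point of the contact set,
$y^au_y$ extends to an even $L_{-a}$-harmonic function. By
\cite[Theorem~B.1 and Corollary~B.4]{JP}, its trace is real analytic and
not identically zero, which settles the remaining part.

Fix $\sigma\in(n-1,n-2s)$. By compactness there are $r_0,\theta_0>0$
such that, for every $u\in\cS(2)$, the set $Z_{\theta_0}(u)$ is covered
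by balls $B'_{r_l}(x_l)$ with $|x_l|\le1$, $r_0\le r_l\le1/2$ and
$\sum r_l^\sigma\le1$. We apply this again to each $u_{x_l,r_l}$, and so
on, and stop when a radius falls below $\rho$. Since
$\|u\|_{x,r}\ge cr^k$, the final balls cover $Z_{c\rho^k}(u)$. Their
total capacity is at most $C\rho^{n-2s-\sigma}$.
\end{proof}

\section{The rank of a solution}\label{sec:rank}

In this section we locate the balls on which a solution is not close to
a cylinder. The result plays the role of the cone splitting in
\cite{CN}, but it comes with a polynomial rate.

Fix $\kappa$ that works in Lemma~\ref{lem:three} for $0\le j\le k$, and
let $M$ be a large constant. We say that $w$ is \emph{$j$-slow} at
$(x,r)$ if $\|w\|_{x,Mr}\le M^{\gamma_j}\|w\|_{x,r}$, and
\emph{$j$-fast} otherwise.

\begin{lemma}\label{lem:persist}
Let $0\le j\le k$ and $w\in\cW(B_R(x))$, with $R\ge Mr$.
\begin{enumerate}
\item[(i)] If $\|w\|_{x,Mr}\le4M^{\gamma_j}\|w\|_{x,r}$, then for
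$|x'-x|\le r$ and $\rho\le\rho'\le r$,
\begin{equation}\label{eq:slow}
\|w\|_{x',\rho'}\le C(\rho'/\rho)^{\gamma_j-\kappa}\|w\|_{x',\rho},
\end{equation}
with $C$ independent of $M$. In particular, $w$ is $j$-slow at
$(x',\rho)$ for $\rho\le r/M$.
\item[(ii)] If $w$ is $j$-fast at $(x,r)$, then it is $j$-fast at
$(x,\rho)$ for $Mr\le\rho\le R/M$, and
\begin{equation}\label{eq:fast}
\|w\|_{x,r}\le C(r/\rho)^{\gamma_j+\kappa}\|w\|_{x,\rho}
\qquad\text{for }r\le\rho\le R.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) we have $\|w\|_{x',Mr/2}\le CM^{\gamma_j}\|w\|_{x',2r}$. Apply
Lemma~\ref{lem:three} with the radii $\rho,2r,Mr/2$. Its last term is
absorbed if $M$ is large, which gives \eqref{eq:slow} for $\rho'=2r$. A
second application, with the radii $\rho,\rho',2r$, gives the general
case. The first claim in (ii) follows from (i). For \eqref{eq:fast}, use
the radii $r,Mr,\rho$ and absorb the first term.
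\end{proof}

Note that \eqref{eq:fast} holds for every $w\in\cW$ when $j=-1$, since
$\gamma_{-1}+\kappa<0$.

\begin{definition}
For a solution $u$, let $i_j(x,r)$ be the number of positive eigenvalues
of the quadratic form
\[
z\mapsto\|\pa_zu\|_{x,Mr}^2-M^{2\gamma_j}\|\pa_zu\|_{x,r}^2,\qquad z\in\R^n.
\]
The \emph{rank} of $u$ at $(x,r)$ is $\sum_{j=0}^ki_j(x,r)$. Let
$\cS_m(T)$ be the set of $u\in\cS(T)$ whose rank at $(x,r)$ is at most
$m$ whenever $B_{2Mr}(x)\subset B_{e^T}$.
\end{definition}

By Lemma~\ref{lem:persist}(i), $i_j(x',r')\le i_j(x,r)$ if $|x'-x|\le r$
and $r'\le r/M$. Hence, if $u$ is doubling in $B_r(x)$ as in
\eqref{eq:class},
\begin{equation}\label{eq:inherit}
\text{rank at }(x,r)\le m\quad\Longrightarrow\quad
u_{x,e^{-T}r}\in\cS_m(T).
\end{equation}
Also, $\cS_{-1}(T)=\emptyset$ and $\cS_{n(k+1)}(T)=\cS(T)$. We measure
the distance to cylinders by
\[
\delta(x,r)=\min\Bigl\{\frac12,\ \min_{|z|=1}
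\frac{r\|\pa_zu\|_{x,r}}{\|u\|_{x,r}}\Bigr\}.
\]

\begin{proposition}\label{prop:axis}
There is $C_1$ such that for every $u\in\cS_m(C_1T)$ there is a point
$x_0$, $|x_0|\le e^T$, with
\[
|x-x_0|\le C\delta(x,r)^{-C}r\qquad\text{for all $T$-pairs $(x,r)$ of rank }m.
\]
\end{proposition}

\begin{proof}
Call a $T$-pair a \emph{node} if it has rank $m$ and
$\delta(x,r)\ge e^{-2T}$. For the other pairs the inequality holds with
any $|x_0|\le e^T$, so we may assume that nodes exist. Put
$R=e^{C_1T}/(4M)$. All points and radii used in Steps 1--3 are bounded
by $e^{CT}$, with $C$ independent of $C_1$. They are therefore much
smaller than $R$.

At a node, every $i_j$ has the same value as at $(0,R)$. Choose
subspaces $V_j^-$ of dimension $n-i_j$ such that $\pa_zu$ is $j$-slow at
$(0,R)$ for $z\in V_j^-$. For a given node, choose $V_j^+$ of dimension
$i_j$ such that $\pa_zu$ is $j$-fast at the node for
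$0\ne z\in V_j^+$. Then $\R^n=V_j^-\oplus V_j^+$. We also put
$V_{-1}^-=\{0\}$ and $V_{-1}^+=\R^n$.

If $i_k>0$, then \eqref{eq:fast} and \eqref{eq:class} give
$\delta(x,r)\le Cr/R$, which is impossible at a node. Hence
$V_k^-=\R^n$, and every $\pa_zu$ is doubling, by \eqref{eq:slow}. Let
$D_z=u(\cdot+z)-u\in\cW$. By Caccioppoli's inequality,
\begin{equation}\label{eq:D}
\|D_z-\pa_zu\|_{x,\rho}\le C\frac{|z|}\rho\|\pa_zu\|_{x,\rho}
\qquad\text{for }|z|\le\rho\le R/4.
\end{equation}
Using this at the scales $R/4$ and $R/(4M)$, we see that for
$z\in V_j^-$ both $\pa_zu$ and $D_z$ satisfy \eqref{eq:slow} throughout
the region that we consider.

We will also use the following consequence of the triangle inequality.
Suppose that $w=w'+w''\in\cW$, that $w''$ satisfies \eqref{eq:slow}, and
that $\|w'\|_{x,M\rho}\ge\frac12M^{\gamma_j}\|w'\|_{x,\rho}$. Then, for
$M$ large,
\begin{equation}\label{eq:trans}
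\|w'\|_{x,M\rho}\le C\|w\|_{x,M\rho}.
\end{equation}

\medskip\noindent\emph{Step 1.} Let $(x,r)$ be a node,
$\delta=\delta(x,r)$ and $A\ge1$. We claim that
\begin{equation}\label{eq:proper}
\|u\|_{x+z,r}\le A\|u\|_{x,r}\quad\Longrightarrow\quad|z|\le C(A/\delta)^Cr.
\end{equation}
We prove this for $z\in V_j^-$ by induction on $j$, the case $j=-1$
being trivial. Write $z=z'+z''$ with $z'\in V_{j-1}^+$ and
$z''\in V_{j-1}^-$. Applying \eqref{eq:trans} at level $j-1$ to
$\pa_zu=\pa_{z'}u+\pa_{z''}u$ gives $|z'|\le C|z|/\delta$. So $z'$ and
$z''$ stay in the admissible range.

Suppose that $|z'|\ge r$, and let $\rho$ be a large constant multiple of
$|z'|$. By \eqref{eq:D} and Lemma~\ref{lem:persist}(ii), we can apply
\eqref{eq:trans} at level $j-1$ to $D_z=D_{z'}+D_{z''}(\cdot+z')$. This
gives $\|\pa_{z'}u\|_{x,M\rho}\le C\|D_z\|_{x,M\rho}$, which is also
clear when $j=0$. Now use \eqref{eq:fast} at level $j-1$ for
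$\pa_{z'}u$ and \eqref{eq:slow} at level $j$ for $D_z$. We obtain
\[
\delta\frac{|z'|}r\|u\|_{x,r}\le\|\pa_{z'}u\|_{x,r}
\le C\Bigl(\frac\rho r\Bigr)^{1-2\kappa}\|D_z\|_{x,r}
\le CA\Bigl(\frac{|z'|}r\Bigr)^{1-2\kappa}\|u\|_{x,r}.
\]
Thus $|z'|\le C(A/\delta)^Cr$ in all cases. By \eqref{eq:class},
$\|u\|_{x+z'',r}\le C(A/\delta)^C\|u\|_{x,r}$, and the induction
hypothesis bounds $z''$.

\medskip\noindent\emph{Step 2.} For a node $(x,r)$ put
$\tilde r=C\delta^{-C}r$, with $C$ large. We claim that
\begin{equation}\label{eq:minimal}
\|u\|_{x,\rho}\le C\|u\|_{x+z,\rho}\qquad\text{for }\rho\ge\tilde r
\text{ and all $z$ in the admissible range}.
\end{equation}
Let $j\ge0$ be the smallest index with $i_j=0$, so that every $D_z$ is
$j$-slow. If \eqref{eq:minimal} fails with a large constant, then $-u$
is relatively close to $D_z$ on both $B_\rho(x)$ and $B_{M\rho}(x)$.
Lemma~\ref{lem:persist}(i) then applies to $u$ at $(x,\rho)$. For a unit
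vector $e\in V_{j-1}^+$, estimates \eqref{eq:fast} and \eqref{eq:slow}
give
\[
r\|\pa_eu\|_{x,r}\le C(r/\rho)^{\gamma_j+\kappa}\|u\|_{x,\rho}
\le C(r/\rho)^{2\kappa}\|u\|_{x,r}.
\]
This contradicts $\rho\ge\tilde r$.

\medskip\noindent\emph{Step 3.} Choose a node $(x_0,r_0)$ such that
$\tilde r_0\le2\tilde r$ for all nodes $(x,r)$. By \eqref{eq:minimal} at
$(x_0,r_0)$,
\[
\|u\|_{x_0,r}\le\|u\|_{x_0,2\tilde r}\le C\|u\|_{x,2\tilde r}
\le C\delta(x,r)^{-C}\|u\|_{x,r}.
\]
We conclude by \eqref{eq:proper}.
\end{proof}

When $\delta$ is small, the solution is close to one in lower dimension.

\begin{lemma}\label{lem:cyl}
Let $u\in\cS(2)$, let $\rho$ be small, and assume that
$\|\pa_{x_1}u\|_1\le\rho^{k+2}$. Then there is a solution $v$ in
$B_\rho$, independent of $x_1$, with
$\sup_{B_\rho}|u-v|\le C\rho^2\|u\|_\rho$.
\end{lemma}

\begin{proof}
Write $X=(x_1,X')$. Let $v(X')$ be the solution in $\{|X'|<\rho\}$ with
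boundary values $u(0,X')$. Consider the cylinder
$\{|x_1|<1/4,\ |X'|<\rho\}$. In it $|u-v|$ is $L_a$-subharmonic, and
$x_1^2+\rho^2-|X'|^2$ is $L_a$-superharmonic. Since
$|\pa_{x_1}u|\le C\rho^{k+2}$ there, the maximum principle gives
\[
|u-v|\le C\rho^{k+2}+C\|u\|_\rho\,(x_1^2+\rho^2-|X'|^2).
\]
It remains to recall that $\|u\|_\rho\ge c\rho^k$.
\end{proof}

\section{Improvement of semialgebraic approximations}\label{sec:newton}

We now show that the error of an approximation can be squared, at the
price of raising its complexity to a fixed power. The facts listed in
Appendix~\ref{sec:semi} are used freely.

\begin{definition}
A \emph{library} is a semialgebraic function
$F\colon[0,1]^d\times B_1\to\R$. It \emph{$\theta$-covers} $u$ if
$\sup_{B_1}|F(p,\cdot)-u|\le\theta$ for some $p$. A semialgebraic
function $\Theta\colon\R^{d_0}\times B_1\to\R$ \emph{$\theta$-decodes}
$u$ if
\[
\sup_{B_1}|\Theta(q,\cdot)-\lambda u|\le C_0|q-\lambda\Pi u|+\lambda\theta
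\qquad\text{for all }q\in\R^{d_0},\ \lambda\ge0.
\]
Here $C_0$ is a constant fixed by the next lemma.
\end{definition}

Using one more parameter, we can merge several libraries into one, whose
complexity is comparable to the sum of theirs. Libraries with $d=0$ are
single functions.

\subsection{From libraries to decoders}
A library may contain functions that are far from all solutions. We
remove them with a monotone finite difference test.

\begin{lemma}\label{lem:decode}
There is $c_0>0$ with the following property. Let $F$ be a library of
complexity $K$, and let $R=\theta^{-c_0}$. Then there are a
semialgebraic family $\cV$ of functions on $B_2$ and a function
$\Theta$, both of complexity at most $K^C$, such that:
\begin{enumerate}
\item[(i)] every $v\in\cV$ is within $1/R$, on $B_2$, of a solution $v'$
in $B_R$ with $|v'|\le CR^k$;
\item[(ii)] if $u\in\cS(\log R+2)$ and $F$ $\theta$-covers $u_{0,R}$,
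then $u/|\Pi u|$ is within $1/R$ of a member of $\cV$ on $B_2$, and
$\Theta$ $CR^{-1/2}$-decodes $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $h_0,h,h_1,h_2,\theta$, in this order, so that each is a large
fixed power of the preceding one. Fix a rational $\sigma\in(0,2s]$. Let
$\mathcal L$ be the centered difference approximation of
$\Delta+(a/y)\pa_y$ with step $h_2$. It is monotone in $\{y\ge h_1\}$.
We say that a function $v$ on $B_1\cap\{y\ge0\}$ \emph{passes the test}
if
\begin{enumerate}
\item[(a)] $|v|\le C$, $v\ge-\theta$ on $B_1'$, and
$|v(X)-v(X')|\le C|X-X'|^\sigma+2\theta$;
\item[(b)] $|\mathcal Lv(X)|\le h_0$ for $|X|\le1-h_0$, $y\ge h_1$;
\item[(c)] $|\min\{v(X),v(X)-v(x,h)\}|\le h_0h^{2s}$ for $|X|\le1-h_0$,
$y<h_1$.
\end{enumerate}
For $v=F(p,\cdot)$ these are semialgebraic conditions on $p$. Solutions
satisfy
\[
u(x,y)=u(x,0)+\frac{y^{2s}}{2s}\pa_y^au(x)+O(y^{2s+c}).
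\]
Hence (b) and (c) hold for every function within $\theta$ of a solution
in $B_1$ that is bounded by a given constant. In particular, every
function within $\theta$ of a member of $\cS(2)$ passes the test.

Conversely, suppose that $v$ passes. By inf-convolution, $v$ is within
$C\theta$ of a H\"older continuous function that is nonnegative on
$B_1'$. Let $u'$ be the solution in $B_1$ with these boundary values.
For $X_0=(x_0,y_0)\in\pa B_1$ with $y_0\ge0$, the function
$(1-x\cdot x_0-|y|y_0)^{\sigma/2}$ is an $L_a$-superharmonic barrier at
$X_0$. Therefore $|v-u'|\le\e$ for $|X|\ge1-h_0$, where
$\e=Ch_0^{\sigma/2}$.

Let $B=3-|X|^2-y^{2s}\ge1$. Suppose that $v-u'-2\e B$ has a positive
supremum, and let $X$ be a point where it is almost attained. Then
$|X|<1-h_0$. If $y\ge h_1$, we contradict (b), because
$\mathcal LB\le-1$. If $y<h_1$, then $B(X)-B(x,h)\ge h^{2s}/2$. So both
entries of the minimum in (c) are larger for $v$ than for $u'$ by at
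least $\e h^{2s}/2$, and we contradict (c). The same argument applies to
$u'-v$. Thus $|v-u'|\le\theta^c$.

Let $\cV$ consist of the functions $\lambda F(p,\cdot/R)$, where
$F(p,\cdot)$ passes the test and $0\le\lambda\le CR^k$. If $c_0$ is
small, then (i) and the first part of (ii) hold. For $|q|=1$, select
$v\in\cV$ that minimizes $|\Pi v-q|$ up to $1/R$, and put
$\Theta(q,\cdot)=v$. Lemma~\ref{lem:sample}(i), applied to
$v'-u/|\Pi u|$, gives
\[
\sup_{B_1}\bigl|v-u/|\Pi u|\bigr|\le C\bigl|q-\Pi u/|\Pi u|\bigr|+CR^{-1/2}.
\]
Finally, extend $\Theta$ so that it is $1$-homogeneous in $q$.
\end{proof}

\subsection{One Newton step}
We say that $F$ $\eta$-covers $u$ \emph{with mass} $\mu$ if the set of
$p$ with $\sup_{B_1}|F(p,\cdot)-u|\le\eta$ has measure at least $\mu$.

\begin{lemma}\label{lem:newton}
Fix $b\ge2$, and allow the constants to depend on it. Let
$\zeta^b\le\eta\le\zeta^2$. Let $F$ and $\Theta$ have complexity at most
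$K$, where $K\ge|\log\zeta|$. Consider those $u\in\cS(5)$ for which
$\Theta$ $\zeta^2$-decodes $u_{x,\rho}$ whenever $|x|\le1$ and
$\eta^{1/s}\le\rho\le C\eta^{1/(2k)}$.
\begin{enumerate}
\item[(i)] If $F$ $\eta$-covers $u$, then $u_{0,1/16}$ is
$\eta\zeta^{\alpha/4}$-covered by a single function of complexity at
most $K^C$.
\item[(ii)] Let $r=\zeta^{\alpha/(4k)}$. There is a library $F'$,
independent of $u$, with at most $C$ parameters and complexity at most
$K^C$, that has the following property. If $F$ $\eta$-covers $u$ with
mass $e^{-K}$, then $F'$ $\eta\zeta^{\alpha/4}$-covers $u_{0,r}$ with
mass $e^{-K^C}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove both parts together. In case (i) we put $r=1/16$, freeze a good
parameter, and regard $F$ as a single function. Let $L=|\log\eta|$,
$A=\eta^{-2}$ and $Q=[-1,1]^n$.

\medskip\noindent\emph{Step 1: the potential.} Let
$E_p=\{x\in B_1':F(p,x,0)\le\eta\}$. After replacing $K$ by $K^C$, this
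family is described by the signs of nonzero polynomials $P_l(p,x)$ whose
degrees add up to at most $K$. Normalize them so that the maximum of
$|P_l|$ on $[0,1]^d\times Q$ is $e^{2K^3}$. Define $W_p$ by
\eqref{eq:pot}, with $\Sigma$ the set of strict sign conditions that
imply $x\in E_p$. Then $0\le W_p\le A$, and
$|W_p-A1_{E_p}|\le AKe^{-K^3}$ outside the set
\[
\Omega_p=\{x\in Q:\min_l|P_l(p,x)|\le e^{K^3}\}.
\]
By the Remez inequality, $|\Omega_p|\le e^{-K^2/2}$ for all $p$ outside
a set of measure $e^{-2K}$. In case (i) there is no exceptional set.
These errors are smaller than any fixed power of $\eta$. From now on $p$
is not exceptional and $|F(p,\cdot)-u|\le\eta$. Thus
\[
B_1'\cap\{u=0\}\subset E_p\subset\{u\le2\eta\}.
\]

\medskip\noindent\emph{Step 2: the linear problem.} Let $G(X,Y)$ be the
Green function of $-L_a$ in $\R^{n+1}_+$ with the boundary condition
$\pa_y^aw=W_pw$. We write $Gf$ for the potential of a source $f\,y^adX$,
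and $G[g]$ for that of a source $g\,dx$ on $\R^n$. We have
$0\le G\le C|X-Y|^{2s-n}$. By the maximum principle, $G[W_p]\le1$ and
$G[W_p1_Z]\le\psi_Z$ for compact sets $Z$.

Let $\chi\in C_0^\infty(B_1)$ be radial, with $0\le\chi\le1$ and
$\chi=1$ on $B_{2/3}$. Then
\[
\chi u=Gf+G[\chi(W_pu-\pa_y^au)],\qquad
f=-2\D u\cdot\D\chi-u|y|^{-a}L_a\chi,
\]
and $f$ is bounded. Let $Z$ be the closure of
$B_1'\cap\{0<u\le2\eta\}$. Outside $\Omega_p$ we have
\[
0\le\chi(W_pu-\pa_y^au)\le2\eta W_p1_Z+C\eta^2W_p+C\eta^21_{B_1'}.
\]
Hence $|u-Gf|\le2\eta\psi_Z+C\eta^2$ in
$B_{1/4}\cap\{y\ge c\eta^{1/s}\}$. Note that $\pa_y^au=0$ on $Z$. We
split $Z$ into dyadic annuli around $x$, and apply \eqref{eq:psi} and
Lemma~\ref{lem:cap} at each scale $2^ly$. This gives
\begin{equation}\label{eq:gain}
|u-Gf|(x,y)\le C\eta\min\Bigl\{1,\ L\Bigl(\frac\eta{\|u\|_{x,y}}\Bigr)^\alpha\Bigr\}+C\eta^2
\qquad\text{for }y\ge c\eta^{1/s}.
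\end{equation}

\medskip\noindent\emph{Step 3: replacing $Gf$ by a semialgebraic
function.} Discarding the part of $f$ in $\{y\le\eta^2\}$ changes $Gf$
by at most $C\eta^2$ in $B_{1/2}$. The functions $G(\cdot,Y)$ with
$|Y|\ge2/3$ are uniformly bounded in $B_{1/2}$, and their linear
combinations and averages belong to $\cW(B_{1/2})$.

By Lemma~\ref{lem:sample} there are $J$ points such that every bounded
$w\in\cW(B_{1/2})$ vanishing at them satisfies
$\sup_{B_{2r}}|w|\le C\eta^2\|w\|_{1/2}$. In case (i) we have
$J\le L^C$. In case (ii) we rescale Lemma~\ref{lem:sample}(i) by $r$ and
take $j$ with $r^j\le\eta^2$, so that $J\le C$. By Carath\'eodory's
theorem, the values of $Gf$ at these points agree with those of a sum
\[
\sum_{l=0}^Jc_lG(\cdot,Y_l),\qquad\sum|c_l|\le C,\quad
Y_l\in\{2/3\le|Y|\le1,\ y\ge\eta^2\}.
\]
So this sum is within $C\eta^2$ of $Gf$ in $B_{2r}$.

By \eqref{eq:G} and Theorem~\ref{thm:green}, the sum is within $\eta^2$,
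in $B_{2r}\cap\{y\ge c\eta^{1/s}\}$, of a semialgebraic function $w$ of
complexity at most $K^C$. In case (ii) we apply the theorem with
$(p,X,Y)$ as variables. Then $w$ depends semialgebraically on the
boundedly many parameters $p,c_l,Y_l$. Estimate \eqref{eq:gain} holds
for $w$ in place of $Gf$, and it survives perturbations of $c_l$ and
$Y_l$ of size $\eta^C$.

\medskip\noindent\emph{Step 4: recovering $u$ up to the thin space.} Let
$X=(x,y)\in B_r$ with $y\ge0$, and put $y_0=\max\{y,\eta^{1/s}\}$. Write
$q_\rho=\Pi(w(x+\rho\,\cdot\,))$. By \eqref{eq:embed} and
\eqref{eq:gain}, $|q_\rho|$ is comparable to $\|u\|_{x,\rho}$, up to an
error $C\eta$. Let $\rho$ be the first of the radii $2^ly_0$, $l\ge0$,
for which $|q_\rho|\ge\eta/\zeta$.

If $\rho=y_0$, we approximate $u(X)$ by $w(x,y_0)$. By \eqref{eq:gain}
and the $C^{0,2s}$ bound, the error is at most $CL\eta\zeta^\alpha$.

If $\rho>y_0$, then $\|u\|_{x,\rho}\approx\eta/\zeta$. Hence
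$\rho\le C(\eta/\zeta)^{1/k}$, which is at most $r$ and at most
$C\eta^{1/(2k)}$. We approximate $u(X)$ by
$\Theta(q_\rho,(0,y/\rho))$. By \eqref{eq:gain}, the error is at most
\[
CL\eta\zeta^\alpha+C(\eta/\zeta)\zeta^2\le CL\eta\zeta^\alpha.
\]

Only $CL$ radii are involved, so this procedure defines a semialgebraic
function of complexity at most $K^C$. We rescale it by $r$ and divide by
$\|u\|_r\ge cr^k$. In case (ii) the normalizing factor is one more
parameter. The final error is less than $\eta\zeta^{\alpha/4}$, and the
bound on the mass follows from Steps 1 and 3.
\end{proof}

\begin{proposition}\label{prop:refine}
Let $S\le L$, and let $F$ be a library of complexity at most $K$, with
$K\ge L$. There is a library $F'$ with $d_0$ parameters and complexity
$K'$, where
\[
\log K'\le C(L/S)^C\log K,
\]
that has the following property. If $u\in\cS(3CL)$ and $F$
$e^{-S}$-covers all $CL$-rescalings of $u$, then $F'$ $e^{-L}$-covers
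$u$.
\end{proposition}

\begin{proof}
It suffices to treat $L=2S$. The general case follows by iterating about
$\log_2(L/S)$ times, since the ranges of rescalings form a geometric
sum.

Let $\theta=e^{-S}$ and $\zeta=\theta^{c_0/5}$. By
Lemma~\ref{lem:decode}, there is $\Theta$ that $\frac12\zeta^2$-decodes
all rescalings of $u$ in a slightly smaller range. Restricted to a fixed
cube of values of $q$, it is also a library, and it $\zeta^2$-covers
these rescalings with mass $c\zeta^{2d_0}$.

Choose $J\le C$ with $\zeta^{2+J\alpha/4}\le\theta^{5/c_0}$, and put
$R=\theta^{-5}$. We apply Lemma~\ref{lem:newton}(ii) $J$ times, always
with the same $\Theta$, starting from $u_{0,Rr^{-J}}$. The result is a
library of complexity at most $K^C$ that $\theta^{5/c_0}$-covers
$u_{0,R}$. A last application of Lemma~\ref{lem:decode} gives a function
that $C\theta^{5/2}$-decodes $u$. We take it as $F'$.
\end{proof}

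\section{Approximation near an axis}\label{sec:axis}

In this section we are given $\beta_0\in(0,1)$, a constant $C_2$, and
libraries $F_S$, for all large $S$. They have a fixed number of
parameters and complexity at most $\exp(CS^{\beta_0})$. Constants may
depend on these data.

\begin{definition}\label{def:axis}
A point $x_0$ is a \emph{$T$-axis} of $u$ if, for every large $S$, the
library $F_S$ $e^{-S}$-covers all $T$-rescalings $u_{x,r}$ with
$r\le e^{-C_2S}|x-x_0|$. Let $\cA(T)$ be the set of $u\in\cS(3T)$ for
which $0$ is a $T$-axis. A \emph{$(T,S)$-cell} is a subset of $\cA(T)$
any two members of which satisfy $\|u_t-v_t\|_1\le e^{-S}$ for all
integers $|t|\le T$.
\end{definition}

For an integer $|t|\le T/2$, the map $u\mapsto u_t$ sends $\cA(T)$ into
$\cA(T/2)$, and $(T,S)$-cells to $(T/2,S)$-cells. Our goal is to cover
$\cA(T)$ by a library of low complexity. We treat first one solution,
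then one cell, and finally we count the cells.

\begin{lemma}\label{lem:single}
There is $\beta_1\in(\beta_0,1)$ such that every $v\in\cA(CS)$ is
$e^{-S}$-covered by a single function of complexity at most
$\exp(CS^{\beta_1})$.
\end{lemma}

\begin{proof}
Let $S'=S^{1-\sigma}$, with $\sigma>0$ small. For
$\frac12e^{-S/s}\le|x|\le1$ put $r=e^{-C_2S'}|x|$. Then $F_{S'}$
$e^{-S'}$-covers $v_{x,r}$. We improve this approximation by repeated
use of Lemma~\ref{lem:newton}(i).

Suppose that the current error is $\eta\ge e^{-2S}$. The rescalings that
must be decoded have radii at most $C\eta^{1/(2k)}$ times the distance
of their centers from the origin. Take $\theta=\eta^c$, with $c$ small.
Then $F_{|\log\theta|}$ $\theta$-covers the rescalings with the same
centers and radii $\theta^{-c_0}$ times larger. So
Lemma~\ref{lem:decode} provides the required $\Theta$, with
$\zeta=\theta^{c_0/5}$. Each step therefore replaces $\eta$ by
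$\eta^{1+c}$, divides the radius by $16$, and raises the complexity to a
fixed power.

After $C\log(S/S')$ steps we have approximated $v$ within $e^{-S}$ on
$B_{\tau|x|}(x)$, where $\tau\ge e^{-CS'}$. The complexity is at most
$\exp(C(S/S')^CS^{\beta_0})$.

The set $B_1^+\setminus B_{e^{-S/s}}$ can be covered by $Se^{CS'}$
balls, each of which is either of this kind or is a Whitney ball in
$\R^{n+1}_+$. On a Whitney ball $v$ is analytic, and we use its Taylor
polynomial of degree $CS$. On $B_{e^{-S/s}}$ we use the constant $v(0)$.
The total complexity is at most
$\exp(CS^{1-\sigma}+CS^{\beta_0+C\sigma})$.
\end{proof}

\begin{lemma}\label{lem:cell}
Let $S\le L$ and $\log L\le S^{\beta_1}$. Every $(CL,S)$-cell is
$e^{-L}$-covered by a library with $d_0$ parameters and complexity at
most $\exp(C(L/S)^CS^{\beta_1})$.
\end{lemma}

\begin{proof}
Fix $v$ in the cell, and let $\tilde v_t$ be the approximation of $v_t$
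given by Lemma~\ref{lem:single}. Let $S'=cS$. Take $u$ in the cell and a
rescaling $u_{x,r}$ in the range required by
Proposition~\ref{prop:refine}. If $r\le e^{-C_2S'}|x|$, then $F_{S'}$
$e^{-S'}$-covers $u_{x,r}$. Otherwise there is an integer $t$ with
$2(|x|+r)\le e^t\le Ce^{C_2S'}r$. Then $u_{x,r}$ is within
$e^{CS'-S}\le e^{-S'}$ of $\lambda\tilde v_t(e^{-t}(x+r\,\cdot\,))$, for
some $\lambda\le e^{CS'}$.

We merge $F_{S'}$ with these $CL$ families, whose parameters are
$\lambda,x,r$, and apply Proposition~\ref{prop:refine}.
\end{proof}

The next lemma uses the gradient structure of the rescaling flow.

\begin{lemma}\label{lem:count}
There is $b>0$ such that, for $\log T\le S\le T^{b/2}$, the set
$\cA(2T)$ is a union of at most $\exp(CT^{1-b/2})$ $(T,S)$-cells.
\end{lemma}

\begin{proof}
Let $0<b\le1/4$. Cover $[-T,T]$ by consecutive intervals $I$ with
integer endpoints and length $\ell=\lceil T^b\rceil$. Call $I$
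\emph{quiet} for $u$ if $N(u,e^t)$ varies by at most $T^{-1/2}$ on the
concentric interval $3I$. At most $CT^{1/2}$ intervals are not quiet.

To each $u$ we attach a record. It lists the quiet intervals, and
contains the following numbers, rounded to multiples of $e^{-2S}$. If
$I$ is not quiet, we record $\Pi u_t$ for all integers $t\in I$. If
$I=[t_0,t_1]$ is quiet, we record $\Pi u_{t_0}$, $\Pi u_{t_1}$ and
$\log(\|u\|_{e^{t_1}}/\|u\|_{e^{t_0}})$. The number of records is at
most
\[
\exp\bigl(CS(T/\ell+\ell T^{1/2})\bigr)\le\exp(CT^{1-b/2}).
\]
We claim that solutions $u,v$ with the same record lie in one cell. By
\eqref{eq:embed}, only a quiet interval $I=[t_0,t_1]$ needs an argument.

Multiply $v$ by a constant so that
$\|v\|_{e^{t_1}}=\|u\|_{e^{t_1}}$. Put $w=u-v$ and
$g(t)=\|w\|_{e^t}/\|u\|_{e^t}$. Then $g\le Ce^{-2S}$ at $t_0$ and $t_1$.
By \eqref{eq:almgren} and the H\"older estimates, there are
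$\lambda\ge0$ and a normalized profile $\varphi$ such that, after $u$
and $v$ are multiplied by a common constant,
\begin{equation}\label{eq:quiet}
|e^{-\lambda t}u(e^t\omega)-\varphi(\omega)|\le\theta
\qquad\text{for }t\in3I,\ \omega\in\pa B_1.
\end{equation}
Here $\theta=T^{-c}$, with $c$ independent of $b$. The analogous
estimate holds for $v$. Since the records agree, it holds with the same
$\lambda$ and $\varphi$, and with $C\theta$ in place of $\theta$. We
will show that
\begin{equation}\label{eq:convex}
\log g(t+1)-2\log g(t)+\log g(t-1)\ge-\theta^c
\end{equation}
at every integer $t_0<t<t_1$ where $g(t)\ge e^{-3S}$. If $b$ is so small
that $\ell^2\theta^c\le1$, the discrete maximum principle then gives
$g\le Ce^{-2S}$ at all integers in $I$. This proves the claim.

Rescale so that $t+1=0$ and $\|u\|_1=1$. Then $|w|\le C\theta$ in $B_2$.
By interpolation with the H\"older estimates,
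$|\pa_y^aw|\le\theta_1$ on $B_1'$, where $\theta_1=\theta^c$. Let $E$ be
the open cone $\{x\neq0:\varphi(x/|x|)<C\theta\}$ in $\R^n$, and let
$Z=Z_{\theta_1}(u)\cup\overline{B'_{\theta_1}}$. By \eqref{eq:quiet},
each $x\in B_1'\setminus Z$ is of one of two types. Either $u=v=0$ near
$x$ in $\R^n$ and $x\in E$, or $u,v>0$ near $x$ and
$x\notin\overline E$.

Let $\tilde w$ minimize the weighted Dirichlet energy in $B_1$ among
functions that vanish on $E$ and equal $(1-\psi_Z)w$ on $\pa B_1$. By
the maximum principle, $|\tilde w-w|\le2\psi_Z\sup_{B_1}|w|$. Since
$g(t)\ge e^{-3S}$, Lemma~\ref{lem:three} with $j=k$ and $R=e^T$ gives
$\sup_{B_1}|w|\le C\|w\|_{e^{-2}}$. So by \eqref{eq:psi} and
Lemma~\ref{lem:cap}, the norms of $w$ and $\tilde w$ at the radii $1$,
$e^{-1}$, $e^{-2}$ agree up to a factor $1+O(\theta^c)$.

Since $E$ is a cone, separation of variables gives
$\|\tilde w\|_r^2=\sum_lc_lr^{2\lambda_l}$ with $c_l\ge0$. Hence
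$\log\|\tilde w\|_{e^t}$ is convex in $t$. By \eqref{eq:quiet},
$\log\|u\|_{e^t}$ is affine up to $O(\theta)$. This proves
\eqref{eq:convex}.
\end{proof}

\begin{proposition}\label{prop:remove}
There is $\beta<1$ such that $\cA(CL)$ is $e^{-L}$-covered by a library
with $d_0+1$ parameters and complexity at most $\exp(CL^\beta)$.
\end{proposition}

\begin{proof}
Put $S_j=L^{(1+\sigma)^{-j}}$. We take $\sigma>0$ so small that
$(S_{j-2}/S_j)^CS_j^{\beta_1}\le S_j$, where $C$ is the constant in
Lemma~\ref{lem:cell}. Let $T_j=2^jC'L$ with $C'$ large, and fix $J\ge2$
with $S_J\le L^{b/2}$. We show by downward induction on $j=J,\dots,2$
that $\cA(2T_J)$ is a union of at most $\exp(CL^{1-c})$
$(T_j,S_j)$-cells. For $j=J$ this is Lemma~\ref{lem:count}.

Consider a $(T_{j+1},S_{j+1})$-cell, with $j\ge2$. Split $[-T_j,T_j]$
into at most $CL/S_{j-1}$ intervals $I$ of length at most $S_{j-1}$. Let
$t_1$ be an integer just above $I$. By Lemma~\ref{lem:cell}, the
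functions $u_{t_1}$, with $u$ in the cell, are $e^{-C''S_{j-1}}$-covered
by a library with $d_0$ parameters and complexity at most
$e^{CS_{j+1}}$. Here $C''$ is a constant as large as we please. Hence,
for each integer $t\in I$, the vector $\Pi u_t/|\Pi u_t|$ is within
$e^{-2S_j}$ of a semialgebraic function of the parameter $p$, of
complexity at most $e^{CS_{j+1}}$.

Round the coordinates of these functions to multiples of $e^{-2S_j}$.
Their level sets form a collection of $e^{CS_j}$ semialgebraic subsets
of $[0,1]^{d_0}$, which has at most $e^{CS_j}$ atoms. By
Lemma~\ref{lem:sample}(i), two solutions whose parameters lie in one
atom satisfy $\|u_t-v_t\|_1\le e^{-S_j}$ for all integers $t\in I$.
Doing this for all $I$, we split the cell into at most
$\exp(CLS_j/S_{j-1})\le\exp(CL^{1-c})$ $(T_j,S_j)$-cells. This completes
the induction.

By Lemma~\ref{lem:cell}, each $(T_2,S_2)$-cell is $e^{-L}$-covered by a
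library of complexity at most $e^{CS_2}$. We merge these libraries.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{mthm:III}]
We argue by induction on $n$, for all $k$ at once. For $n=0$ the
solutions are the nonnegative multiples of $1$ and of $-|y|^{2s}$, and
the claim follows from (A5) in Appendix~\ref{sec:semi}.

Let $n\ge1$. We prove the claim for $\cS_m$ in place of $\cS$, by
induction on $m$. It is vacuous for $m=-1$. Let $F_S$ be obtained by
merging two libraries. The first one $e^{-S}$-covers $\cS_{m-1}(CS)$.
The second one consists of the bounded multiples of the rotated
cylinders over the library in dimension $n-1$, taken with a larger
doubling exponent and with accuracy $e^{-2S}$.

Let $u\in\cS_m(C_1T)$, and let $x_0$ be given by
Proposition~\ref{prop:axis}. We claim that $x_0$ is a $T$-axis if $C_2$
is large. Let $(x,r)$ be a $T$-pair with $r\le e^{-C_2S}|x-x_0|$. Put
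$r'=e^{C'S}r$, where $C'$ is a large constant and $C_2$ is much larger.
Then $(x,r')$ is a $T$-pair.

If the rank at $(x,r')$ is less than $m$, then
$u_{x,r}\in\cS_{m-1}(C'S)$ by \eqref{eq:inherit}. If the rank is $m$,
then
\[
\delta(x,r')\le Ce^{-c(C_2-C')S}.
\]
In this case we apply Lemma~\ref{lem:cyl} to a rotation of $u_{x,r'}$,
with $\rho=e^{-C'S+C''S}$ and $1\ll C''\ll C'$. The resulting cylinder
$v$ satisfies $\|v\|_\rho\le C\|v\|_{\rho/2}$. So it is doubling in
$B_{\rho/8}$, with an exponent that depends only on $n,s,k$. It follows
that $u_{x,r}$ is within $C\rho^2e^{kC''S}$ of a bounded multiple of a
cylinder over a member of the class $\cS(C''S-C)$ in dimension $n-1$. In
both cases $F_S$ $e^{-S}$-covers $u_{x,r}$, as claimed.

Now let $T$ be a large multiple of $L$. If $|x_0|\ge e^{C_2L}$, then
$F_L$ $e^{-L}$-covers $u=u_{0,1}$. Otherwise put $R=2e^{C_2L}$. Then
$u_{x_0,R}\in\cA(T/2)$, and
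\[
u=\lambda\,u_{x_0,R}\bigl((\cdot-x_0)/R\bigr),\qquad\lambda\le CR^k.
\]
We cover $u_{x_0,R}$ within $e^{-CL}$ by Proposition~\ref{prop:remove},
and add $\lambda$ and $x_0$ to the parameters. This completes both
inductions.
\end{proof}

Theorems~\ref{mthm:I} and \ref{mthm:II} follow from a bound on the
almost critical values of the frequency. In the rest of this section,
$\|\cdot\|$ is the norm of $L^2(\pa B_1,|y|^a)$ and $N(u)=N(u,1)$.

\begin{proposition}\label{prop:sard}
The set of values $N(u)$, taken over all $u\in\cS(C|\log\e|)$ with
$\|\pa_\nu u-N(u)u\|\le\e\|u\|$, can be covered by
$\exp(C|\log\e|^\beta)$ intervals of length $\e$.
\end{proposition}

\begin{proof}
Let $h=\e^{C}$ and $R=h^{-C}$, with large constants. Apply
Lemma~\ref{lem:decode} to the library from Theorem~\ref{mthm:III}. This
gives a family $\cV$ of complexity at most $K=\exp(C|\log\e|^\beta)$.
Let $\cV'$ consist of those $v\in\cV$ such that $1/2\le|\Pi v|\le2$ and,
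for some $\lambda\in[0,C]$,
\[
|v((1+h)X)-(1+\lambda h)v(X)|\le C\e h\qquad\text{for all }X\in\pa B_1.
\]

Let $u$ be as in the statement. Lemma~\ref{lem:sample}(i), applied to
$X\cdot\D u-N(u)u\in\cW$, shows that this function is bounded by $C\e$
in $B_2$. So the member of $\cV$ that approximates $u/|\Pi u|$ lies in
$\cV'$. Conversely, let $v'$ be a solution associated with some
$v\in\cV'$ by Lemma~\ref{lem:decode}(i). It is bounded in $B_2$ by
Lemma~\ref{lem:sample}(i), and $\|v'\|\approx1$. Since $X\cdot\D v'$ is
H\"older continuous, $\|\pa_\nu v'-N(v')v'\|\le C\e$.

Let $u,v$ be two solutions with $\|u\|=\|v\|=1$. Integrating by parts
and using \eqref{eq:problem}, we get
\begin{align*}
N(v)-N(u)&\ge2\int_{B_1}\D u\cdot\D(v-u)|y|^a
\ge2\int_{\pa B_1}\pa_\nu u\,(v-u)|y|^a\\
&\ge-N(u)\|v-u\|^2-2\|\pa_\nu u-N(u)u\|\,\|v-u\|.
\end{align*}
Together with Lemma~\ref{lem:sample}(i), this has the following
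consequence. If two members of $\cV'$ have $\Pi$-images at distance at
most $\e$, then the frequencies of their associated solutions differ by
at most $C\e^2$.

By (A2), the bounded semialgebraic set $\Pi\cV'$ is covered by $K^C$
images of cubes under maps into $\Pi\cV'$ with bounded gradient. Two
points of one image are joined by a chain of at most $C/\e$ steps of
length $\e$. So the frequency varies by at most $C\e$ over each image.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:I}]
A $\lambda$-homogeneous solution satisfies $\pa_\nu u=\lambda u$ and
$N(u)=\lambda$. We apply Proposition~\ref{prop:sard} with
$k=\lceil\Lambda\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:II}]
For a suitable $k$ we have $u_t\in\cS(|t|-C)$. Put
$V(t)=\|\pa_t\varphi_t\|$, so that
$V=\|\pa_\nu u_t-N(u_t)u_t\|/\|u_t\|\le C$. By \eqref{eq:almgren},
$N'=2V^2$. The times $t\ge-C\log T$ contribute at most $C\log T$ to the
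integral, and the times with $V\le1/T$ contribute at most $1$. We divide
the remaining times into $C\log T$ classes, according to
$\e/2<V\le\e$ with $\e$ dyadic. On such a class $V\,dt\le dN/\e$. Since
$N$ is monotone, Proposition~\ref{prop:sard} bounds the contribution of
the class by $\exp(C(\log T)^\beta)$.
\end{proof}

\appendix

\section{Semialgebraic sets and Lipschitz selections}\label{sec:semi}

We collect here the results that are used without proof. The constants
depend only on the number of real variables.

\smallskip\noindent(A1) \cite{BPR}. Start from at most $K$ sets of
complexity at most $K$, where $K\ge2$. A set defined from them by a
first order formula in boundedly many real variables has complexity at
most $K^C$. It also has a semialgebraic section of complexity at most
$K^C$ over each coordinate projection. The Boolean algebra generated by
the given sets has at most $K^C$ atoms. If a function of one variable
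has complexity $K$, then its domain splits into $K^C$ points and
intervals, on each of which it is $C^1$ and monotone.

\smallskip\noindent(A2) \cite[Theorem~1]{BN}. Let $Y\subset[0,1]^d$ have
complexity $K$ and dimension at most $\mu$, and let $r\ge1$. Then $Y$ is
covered by the images of $K^Cr^\mu$ maps $\phi\colon(0,1)^\mu\to Y$ with
$|D^\sigma\phi|\le\sigma!$ for $|\sigma|\le r$. We may subdivide the
cube and take Taylor polynomials. Therefore $Y$ is within Hausdorff
distance $e^{-L}$ of the union of the images of $(KL)^C$ polynomial maps
$[0,1]^\mu\to[0,1]^d$ of degree at most $CL$.

\smallskip\noindent(A3) The Remez inequality \cite{BG}. Let $P$ have
degree at most $K$, and $\max|P|=1$ on a unit cube. Then the part of the
cube where $|P|\le t$ has measure at most $Ct^{1/K}$. Moreover, the
coefficients of $P$ are at most $e^{CK}$, and its gradient is at most
$CK^2$ on the cube.

\smallskip\noindent(A4) \cite[Theorem~1.1]{FSh}. Let $\Phi$ map a metric
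space to nonempty compact convex subsets of $\R^d$. Suppose that the
restriction of $\Phi$ to any $2^d$ points has a $\lambda$-Lipschitz
selection. Then $\Phi$ has a $C\lambda$-Lipschitz selection.

\smallskip\noindent(A5) The function $y^{2s}$ on $[0,1]$ is within
$e^{-L}$ of a piecewise polynomial function of complexity at most $L^C$.
The same is true on a compact set for a function that is bounded and
holomorphic in a fixed complex neighborhood of it. This follows from
Taylor expansions, on dyadic intervals in the first case.

\section{Green functions with semialgebraic potentials}\label{sec:green}

Let $Q=[-1,1]^n$ and $\sigma(\tau)=\frac12(1+\tau/\sqrt{1+\tau^2})$, so
that $\sigma(\tau)+\sigma(-\tau)=1$. Given $A>0$, real polynomials
$P_1,\dots,P_m$ in $(p,x)\in\R^d\times\R^n$, and
$\Sigma\subset\{\pm1\}^m$, put
\begin{equation}\label{eq:pot}
W_p(x)=A\,1_Q(x)\sum_{\varsigma\in\Sigma}\prod_{l=1}^m\sigma(\varsigma_lP_l(p,x)).
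\end{equation}
Let $\mathcal D=c_s(-\Delta)^s$ be the Dirichlet-to-Neumann map of
$L_a$, and let $k_X(x')=|X-x'|^{-n-2s}$. The Poisson kernel is a
multiple of $y^{2s}k_X$. Hence the Green function from
Lemma~\ref{lem:newton} is
\begin{equation}\label{eq:G}
G(X,X')=(yy')^{2s}\Bigl(g(X,X')+c\int_{\R^n}k_X\,(\mathcal D+W_p)^{-1}k_{X'}\Bigr).
\end{equation}
The first term is the Dirichlet Green function of the half-space, with
\[
g(X,X')=c\int_0^\pi\bigl(|x-x'|^2+y^2+y'^2-2yy'\cos\phi\bigr)^{-\frac{n+2s}2}\sin^{2s}\phi\,d\phi.
\]
The function $g$ is analytic where $|X|<|X'|$, so (A5) applies to it.

It remains to approximate the last integral in \eqref{eq:G}. An
\emph{energy of size $K$} is a function on $[0,1]^d$ of the form
\[
\cE(p)=\int_{\R^n}k_{X(p)}\,(\mathcal D+W_p)^{-1}k_{X'(p)}.
\]
Here $X,X'\colon[0,1]^d\to Q\times[e^{-K},1]$ are polynomial maps,
$m\le K$ and $A\le e^K$. All polynomials involved have degree at most
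$K$ and coefficients at most $e^K$. Since
$\mathcal D+W_p\ge\mathcal D$, we have
\begin{equation}\label{eq:lip}
|\cE|+|\D\cE|\le e^{K^C}.
\end{equation}

\begin{theorem}\label{thm:green}
Given at most $K$ energies of size $K$, there are at most $K^C$
polynomial maps $\phi\colon[0,1]^d\to[0,1]^d$, of degree at most $K^C$,
with the following properties. The union of their images is
$e^{-K}$-dense in $[0,1]^d$. For each given energy $\cE$ and each
$\phi$, the function $\cE\circ\phi$ is within $e^{-K}$ of a polynomial
of degree at most $K^C$.
\end{theorem}

We may enlarge $K$, select for each $p$ a map $\phi$ and a point sent
close to $p$, and use \eqref{eq:lip}. It follows that every linear
combination of these energies with bounded coefficients is within
$e^{-K}$ of a semialgebraic function of complexity at most $K^C$. This
is the form used in Lemma~\ref{lem:newton}.

The proof continues $\cE$ analytically by deforming $\R^n$ inside
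$\C^n$, as in the method of complex scaling \cite{AC}. The deformation
is a quantitative substitute for Mostowski's Lipschitz triviality
\cite{Mos}. We estimate it along a curve of worst points, following an
idea of Kurdyka \cite{Kur}.

\begin{lemma}\label{lem:line}
Write $p=(p',t)$. Given at most $K$ energies of size $K$, there is for
each $p'$ a partition of $[0,1]$ into at most $K^C$ intervals with the
following property. On each interval, every $\cE(p',\cdot)$ is within
$e^{-2K}$ of a polynomial of degree at most $K^C$. The set of triples
$(p',t_0,t_1)$ for which $[t_0,t_1]$ is one of these intervals has
complexity at most $K^C$.
\end{lemma}

\begin{proof}
We fix $p'$ and allow $t$ to be complex, with $|t|\le2$. Let $\mathbb B$
be the closed ball of radius $4\sqrt n$ in $\C^n$, and write
$z^2=\sum z_j^2$. Let $\mathcal P$ be the following list of polynomials
in $(t,z)$, taken over all the given energies:
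\begin{itemize}
\item the polynomials $P_l$, and the coordinates of $X$ and $X'$;
\item $e^{2K}((z-x)^2+y^2)$, for $(x,y)=X(t)$ and for $(x,y)=X'(t)$;
\item $(z_j\pm1)/h$, for $j=1,\dots,n$.
\end{itemize}
Here $h=e^{-K^C}$ is chosen so that $|\D_zP|\le1/h$ on $\mathbb B$ for
all $P\in\mathcal P$. For $\lambda\ge1$, let $\Phi_{t,\lambda}(z)$ be
the compact convex set of $v\in\C^n$ such that $|v|\le\lambda$ and
\begin{equation}\label{eq:constraint}
|\pa_tP+v\cdot\D_zP|\le\lambda(1+|P|^2)^{1/2}\quad\text{at }(t,z),
\qquad\text{for all }P\in\mathcal P.
\end{equation}
Let $\Lambda(t)$ be the infimum of those $\lambda\ge1$ for which
$\Phi_{t,\lambda}$ has a $\lambda$-Lipschitz selection over any $4^n$
points of $\mathbb B$. For $\tau\in[0,1]$ put
$\Lambda^*(\tau)=\sup_{|\upsilon|\le1}\Lambda(\tau+i\upsilon)$. By (A1),
this is a semialgebraic function of $(p',\tau)$ of complexity at most
$K^C$. Taking $v=0$ shows that $\Lambda^*\le e^{K^C}$.

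\medskip\noindent\emph{Step 1.} We claim that
$\int_0^1\Lambda^*\le K^C$. Where $\Lambda^*>2$, select
semialgebraically $t(\tau)=\tau+i\upsilon(\tau)$ and points
$z_1(\tau),\dots,z_{4^n}(\tau)\in\mathbb B$ over which there is no
selection as above with $\lambda=\Lambda^*(\tau)/2$. Let a dot denote
$d/d\tau$, and put
\[
\mu=1+\sum_j|\dot z_j|
+\sum_{j,P}\frac{|\frac d{d\tau}P(t,z_j)|}{(1+|P(t,z_j)|^2)^{1/2}}
+\sum_{j,l}\frac{|\dot z_j-\dot z_l|}{|z_j-z_l|+h}.
\]
The real and imaginary parts of the functions differentiated here are
bounded by $e^{K^C}$ and have at most $K^C$ intervals of monotonicity.
Hence $\int\mu\le K^C$.

Since $|\dot t|\ge1$, the vectors $v_j=\dot z_j/\dot t$ lie in
$\Phi_{t,\mu}(z_j)$ and satisfy $|v_j-v_l|\le\mu(|z_j-z_l|+h)$. In each
real coordinate, replace $v_j$ by $\min_l(v_l+\mu|z_j-z_l|)$. This moves
$v_j$ by at most $C\mu h$, and produces a $C\mu$-Lipschitz selection of
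$\Phi_{t,C\mu}$. Therefore $\Lambda^*\le C\mu$, and the claim follows.

Subdividing the dyadic level sets of $\Lambda^*$, we obtain a partition
of $[0,1]$, up to finitely many points, into $K^C$ open intervals $I$
with
\[
|I|\,\lambda_I\le c/K,\qquad\lambda_I=\sup_I\Lambda^*.
\]
Here $c$ is a constant as small as we please.

\medskip\noindent\emph{Step 2.} Let
$\mathcal R=I+i(-|I|,|I|)$. By (A4), for each $t\in\mathcal R$ there is
a $C\lambda_I$-Lipschitz selection $V(t,\cdot)$ of
$\Phi_{t,2\lambda_I}$ on $\mathbb B$. The last polynomials in our list
give $|V_j|\le C\lambda_I(|z_j\pm1|+h)$. We multiply $V_j$ by a cutoff
that vanishes where $|z_j\pm1|\le h$, which changes it by at most
$C\lambda_Ih$. We then cut off $V$ near $\pa\mathbb B$, mollify it in
$z$, and patch in $t$ by a partition of unity.

The result is a smooth vector field, bounded and Lipschitz in $z$ with
constant $C\lambda_I$. It satisfies \eqref{eq:constraint} with
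$\lambda=C\lambda_I$ for $|z|\le3\sqrt n$, and $V_j=0$ near
$\{z_j=\pm1\}$. Define $\Psi_t\colon\R^n\to\C^n$ by
\[
\pa_\upsilon\Psi_{\tau+i\upsilon}=iV(\tau+i\upsilon,\Psi_{\tau+i\upsilon}),
\qquad\Psi_\tau(x)=x.
\]
Then $\Psi_t-\mathrm{id}$ is smooth and compactly supported, and its
$C^1$ norm is at most $Cc/K$. For $|x|\le2\sqrt n$ and
$P\in\mathcal P$, Gronwall's inequality gives
\begin{equation}\label{eq:close}
|P(t,\Psi_t(x))-P(\tau,x)|\le\frac{Cc}K\bigl(1+|P(\tau,x)|\bigr).
\end{equation}
We have $|\sigma'/\sigma|\le C/(1+|\xi|)$ at the points $\xi$ of a small
conical neighborhood of $\R$. So \eqref{eq:close} shows that
$W_t(\Psi_t(x))=(1+O(c))W_\tau(x)$, where we continue the sum in
\eqref{eq:pot} analytically and keep the factor $1_Q(x)$. The same
relative estimate holds for $k_X$ and $k_{X'}$ on all of $\R^n$.

\medskip\noindent\emph{Step 3.} For $(t,\Psi)$ close to one of the pairs
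$(t,\Psi_t)$, put $J=\det\D\Psi$. Consider the bilinear form on
$\dot H^s(\R^n)$ given by
\[
c_{n,s}\iint\frac{(f(x)-f(x'))(g(x)-g(x'))}{[(\Psi(x)-\Psi(x'))^2]^{(n+2s)/2}}J(x)J(x')
+\int_QW_t(\Psi)fg\,J,
\]
where $c_{n,s}$ is chosen so that $\Psi=\mathrm{id}$ gives
$\mathcal D+W_t$. By Step 2, its coefficients are pointwise within a
factor $1+O(c)$ of the real ones. It is therefore coercive. Let
$\cE(t,\Psi)$ be the pairing of $k_X(\Psi)J$ with the solution for the
source $k_{X'}(\Psi)J$. This is a holomorphic function of $t$ and of
$\Psi-\mathrm{id}\in C^1$, and it is bounded by $e^{K^C}$.

By a change of variables, $\cE(t,\Psi)$ does not change when $\Psi$ is
composed with a real, compactly supported diffeomorphism that preserves
$Q$. So for smooth $\Psi$, the differential $d_\Psi\cE$ annihilates
$(\D\Psi)\xi$ whenever $\xi$ is a smooth, compactly supported, real
vector field with $\xi_j=0$ on $\{x_j=\pm1\}$. By complex linearity, the
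same holds for complex $\xi$. The derivatives of $\Psi_t$ with respect
to $\tau$ and $\upsilon$ have this form, since the $j$-th component of
$\Psi_t$ equals $x_j$ near $\{x_j=\pm1\}$.

Hence $t\mapsto\cE(t,\Psi_t)$ is holomorphic in $\mathcal R$, and it
equals $\cE(p',t)$ for real $t$. We now subdivide $I$ geometrically
toward its endpoints, down to the length $e^{-K^C}$. On the two extreme
pieces we approximate $\cE$ by a constant, using \eqref{eq:lip}. On the
other pieces we use Taylor polynomials of degree $K^C$. By (A1), the
resulting partition depends semialgebraically on $p'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:green}]
We use induction on $d$, the case $d=0$ being trivial. The set of
triples in Lemma~\ref{lem:line} has dimension at most $d-1$. By (A2), it
is within Hausdorff distance $e^{-K^C}$ of the union of the images of
$K^C$ polynomial maps $q\mapsto(p'(q),t_0(q),t_1(q))$, defined on
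$[0,1]^{d-1}$. For each such map and each given energy, consider
\[
(q,\tau)\mapsto\cE\bigl(p'(q),(1-\tau)t_0(q)+\tau t_1(q)\bigr),\qquad\tau\in[0,1].
\]
By Lemma~\ref{lem:line} and \eqref{eq:lip}, this function is within
$\frac12e^{-K}$ of its interpolant in $\tau$ at $K^C$ Chebyshev nodes.
Its values at the nodes are energies of size $K^C$ in the $d-1$
variables $q$. We apply the induction hypothesis to all of these
energies together, with $K$ replaced by $K^C$, and compose the maps. The
images of the compositions are $e^{-K}$-dense, by the gradient bound in
(A3).
\end{proof}

\begin{thebibliography}{CSV20}

\bibitem[AC71]{AC} J. Aguilar and J.-M. Combes, \emph{A class of analytic perturbations for one-body Schr\"odinger Hamiltonians}, Comm. Math. Phys. 22 (1971).

\bibitem[BPR06]{BPR} S. Basu, R. Pollack and M.-F. Roy, \emph{Algorithms in real algebraic geometry}, 2nd ed., Springer, 2006.

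\bibitem[BH03]{BH} M. Bebendorf and W. Hackbusch, \emph{Existence of $\mathcal H$-matrix approximants to the inverse FE-matrix of elliptic operators with $L^\infty$-coefficients}, Numer. Math. 95 (2003).

\bibitem[BN19]{BN} G. Binyamini and D. Novikov, \emph{Complex cellular structures}, Ann. of Math. 190 (2019); arXiv:1802.07577.

\bibitem[BG73]{BG} Yu. Brudnyi and M. Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR-Izv. 7 (1973).

\bibitem[CSS08]{CSS} L. Caffarelli, S. Salsa and L. Silvestre, \emph{Regularity estimates for the solution and the free boundary of the obstacle problem for the fractional Laplacian}, Invent. Math. 171 (2008).

\bibitem[CS07]{CS} L. Caffarelli and L. Silvestre, \emph{An extension problem related to the fractional Laplacian}, Comm. Partial Differential Equations 32 (2007).

\bibitem[Car23]{Car} M. Carducci, \emph{Epiperimetric inequalities in the obstacle problem for the fractional Laplacian}, arXiv:2311.07570.

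\bibitem[CC24]{CC} M. Carducci and R. Colombo, \emph{Generic regularity of free boundaries in the obstacle problem for the fractional Laplacian}, arXiv:2412.16066.

\bibitem[CN13]{CN} J. Cheeger and A. Naber, \emph{Quantitative stratification and the regularity of harmonic maps and minimal currents}, Comm. Pure Appl. Math. 66 (2013).

\bibitem[CSV20]{CSV} M. Colombo, L. Spolaor and B. Velichkov, \emph{Direct epiperimetric inequalities for the thin obstacle problem and applications}, Comm. Pure Appl. Math. 73 (2020).

\bibitem[DKK17]{DKK} B. Dyda, A. Kuznetsov and M. Kwa\'snicki, \emph{Fractional Laplace operator and Meijer G-function}, Constr. Approx. 45 (2017).

\bibitem[Eil01]{Eil} S. Eilertsen, \emph{On weighted fractional integral inequalities}, J. Funct. Anal. 185 (2001).

\bibitem[FKS82]{FKS} E. Fabes, C. Kenig and R. Serapioni, \emph{The local regularity of solutions of degenerate elliptic equations}, Comm. Partial Differential Equations 7 (1982).

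\bibitem[FSh18]{FSh} C. Fefferman and P. Shvartsman, \emph{Sharp finiteness principles for Lipschitz selections}, Geom. Funct. Anal. 28 (2018); arXiv:1801.00325.

\bibitem[FSp18]{FS} M. Focardi and E. Spadaro, \emph{On the measure and the structure of the free boundary of the lower dimensional obstacle problem}, Arch. Ration. Mech. Anal. 230 (2018), with a correction in the same volume; arXiv:1703.00678.

\bibitem[FrS24]{FrS} F. Franceschini and O. Savin, \emph{A note on the frequency gaps between integers in the thin obstacle problem}, arXiv:2412.13425.

\bibitem[GR19]{GRO} N. Garofalo and X. Ros-Oton, \emph{Structure and regularity of the singular set in the obstacle problem for the fractional Laplacian}, Rev. Mat. Iberoam. 35 (2019).

\bibitem[HIK02]{HIK} M. Hinterm\"uller, K. Ito and K. Kunisch, \emph{The primal-dual active set strategy as a semismooth Newton method}, SIAM J. Optim. 13 (2002).

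\bibitem[JP19]{JP} S. Jeon and A. Petrosyan, \emph{Almost minimizers for certain fractional variational problems}, arXiv preprint, 2019.

\bibitem[Kur98]{Kur} K. Kurdyka, \emph{On gradients of functions definable in o-minimal structures}, Ann. Inst. Fourier 48 (1998).

\bibitem[Mos85]{Mos} T. Mostowski, \emph{Lipschitz equisingularity}, Dissertationes Math. 243 (1985).

\bibitem[Sim83]{Sim} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).

\bibitem[Yom87]{Yom} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).

\bibitem[YC04]{YC} Y. Yomdin and G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}

\end{document}
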